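# Supremum functions at generic points: the product problem for weak Asplund spaces and Stechkin's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Banach space is weak Asplund if every continuous convex function on it is generically Gâteaux differentiable. We prove that the product of a weak Asplund space and any separable space is weak Asplund. We prove that a space has a weak Asplund product with every Hilbert space if and only if it belongs to Stegall's class. Assuming $V=L$, we construct a weak Asplund space whose product with a Hilbert space is not weak Asplund. The method is to build a supremum of convex functions whose active index encodes an extra variable. We also answer Stechkin's 1963 question on generic uniqueness of nearest points in the negative, by an explicit example in ZFC.

## 1. Introduction

Let $G=\sup_{t\in T}h_t$ be a supremum of convex functions on a real Banach space. An index $t$ is *active* at $x$ if $h_t(x)=G(x)$. Under compactness and continuity assumptions, Valadier's formula [Va] states that

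$$\partial G(x)=\overline{\operatorname{co}}\bigcup_{t\text{ active at }x}\partial h_t(x).$$

Correa, Hantoute and López [CHL] extended it to discontinuous data. Every continuous convex function is locally a compactly indexed supremum of affine functions. A basic question is therefore whether, at a typical point, the right-hand side reduces to one functional.

A space is *weak Asplund* if this always happens: every continuous convex function on an open convex subset is Gâteaux differentiable on a residual set. The *product problem* asks whether this class is closed under products.

### Previous results

- Separable spaces are weak Asplund (Mazur), and so are quotients of weak Asplund spaces (Asplund). See [Fa, Ph].
- Larman and Phelps [LP] asked in 1979 whether $X\times\mathbb R$ is weak Asplund whenever $X$ is. The Kuratowski–Ulam theorem does not apply, because the set of differentiability points is not known in advance to have the Baire property.
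- Shang's preprint [Sh] announces a positive answer for $X\times\mathbb R$, and hence for finite-dimensional factors. We do not use it.
- For the weaker property of *dense* differentiability, Cheng and Fabian [CF] proved stability under separable factors.
- Stegall [S2] introduced a subclass $\widetilde{\mathcal S}$ with good permanence properties. A space $X$ belongs to it if every minimal usco map from a Baire space into $(X^*,w^*)$ is single-valued on a residual set.
- Kalenda [Ka] found a weak Asplund space outside $\widetilde{\mathcal S}$, under assumptions equiconsistent with a measurable cardinal. See also [KK].

### New results

**Theorem 1.** *If $X$ is weak Asplund and $Z$ is a separable Banach space, then $X\times Z$ is weak Asplund. More generally, a Banach space is weak Asplund if it has a closed weak Asplund subspace with separable quotient.*

**Theorem 2.** *Let $\kappa$ be an infinite cardinal. If $X\times\ell_2(\kappa)$ is weak Asplund, then every minimal usco from a Baire space of weight at most $\kappa$ into $(X^*,w^*)$ is single-valued on a residual set. Consequently,*

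$$X\in\widetilde{\mathcal S}\iff X\times H\text{ is weak Asplund for every Hilbert space }H.$$

Thus Stegall's sufficient condition becomes necessary once Hilbert factors are allowed.

**Theorem 3.** *Assume $V=L$. There is a compact space $K$ such that $C(K)$ is weak Asplund but $C(K)\times\ell_2(\omega_2)$ is not. In particular, $C(K)\notin\widetilde{\mathcal S}$.*

So, if ZFC is consistent, it cannot prove that weak Asplund spaces are closed under products. Theorem 3 also removes the large cardinal from Kalenda's separation. I do not know whether a counterexample exists in ZFC alone. The other theorems use no extra axioms.

The last result concerns uniqueness of the active index for distance functions. Stechkin [St] proved that, for any set in a strictly convex Banach space, the points with at most one nearest point are dense. He proved that they are residual if the norm is locally uniformly convex, and asked whether strict convexity suffices.

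The answer is known to be positive in separable spaces and, more generally, in subspaces of Asplund generated spaces. See [FP] and the surveys [Co, RZ]. For farthest points, generic uniqueness is known in every strictly convex weak Asplund space. Both statements fail in general.

**Theorem 4.** *The formula*

$$N(x)=\Big(\sum_{s,t}e^{-(s-t)^2}|x_s||x_t|\Big)^{1/2}$$

*defines an equivalent strictly convex norm on $\ell_1([0,\frac12])$. In this norm:*

1. *a residual set of points have exactly two farthest points in the set $\{\pm e_t\}$ of signed unit vectors;*
2. *there is a closed set in which a residual set of points have at least two nearest points.*

## 2. Standard facts

"Differentiable" means Gâteaux differentiable. A continuous convex function is differentiable exactly where its subdifferential is a singleton. Products carry the sum norm, duals carry the weak* topology, and $B(x,r)$ is an open ball. For a finite sequence $\sigma$, we write $|\sigma|$ for its length and $[\sigma]$ for the set of its infinite extensions.

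**(V)** If $t$ is active at $x$, then $\partial h_t(x)\subset\partial G(x)$. Hence, if $G$ is differentiable at $x$, every active continuous convex $h_t$ is differentiable there with the same derivative. This is the elementary half of Valadier's formula.

**(B)** (Banach category theorem.) A set is residual if every nonempty open set contains a nonempty open set in which it is residual. Equivalently, a nonmeager set is nonmeager in every nonempty open subset of some nonempty open set.

An *usco* is an upper semicontinuous map with nonempty compact values in a Hausdorff space. We use the following facts from [Fa, Chapter 3]. Every usco contains a minimal one. Minimality is preserved by restriction to open sets and by taking images under continuous maps. A real-valued minimal usco on a Baire space is single-valued on a residual set. Finally:

**(M)** If $\varphi$ is a minimal usco, $U$ and $O$ are open, and $\varphi(U)\cap O\ne\emptyset$, then $\varphi(U')\subset O$ for some nonempty open $U'\subset U$.

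To prove generic single-valuedness of a minimal usco $\varphi:Y\to X^*$ with $Y$ Baire, we may assume $\varphi(Y)\subset B_{X^*}$. Indeed, the closed sets $Y_n=\{y:\varphi(y)\cap nB_{X^*}\neq\emptyset\}$ cover $Y$, so their interiors have dense union. By (M), $\varphi(\operatorname{int}Y_n)\subset nB_{X^*}$. Now use (B) and rescale.

The class $\widetilde{\mathcal S}$ contains all separable spaces and all Asplund spaces, is closed under finite products, and consists of weak Asplund spaces [Fa]. A space is Asplund if and only if all its separable subspaces have separable duals [Ph].

## 3. Separable factors

### A tree of approximate indicator functions

We use the following form of a theorem of Stegall [S1].

> Let $X_0$ be a separable Banach space with nonseparable dual. There are nonempty weak* compact sets $\Delta_s\subset B_{X_0^*}$ and vectors $x_s\in X_0$, indexed by finite binary sequences, such that $\|x_s\|\le2$ and $\Delta_s$ is the disjoint union of $\Delta_{s0}$ and $\Delta_{s1}$. Moreover, the errors $\sup_{f\in\Delta_\emptyset}|f(x_s)-1_{\Delta_s}(f)|$ are at most $1/100$ and tend to $0$ as $|s|\to\infty$.

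**Lemma 5.** *Let $X$ be weak Asplund but not Asplund. There are a continuous map $b\mapsto g_b$ from $\mathbb N^{\mathbb N}$ to $B_{X^*}$ and vectors $e_\sigma\in X$, $\sigma\in\mathbb N^{<\mathbb N}$, with $\|e_\sigma\|\le2$, such that the quantities*

$$\theta_\sigma=\sup_b|g_b(e_\sigma)-1_{[\sigma]}(b)|,\qquad \operatorname{osc}(x,\sigma)=\sup_{b,b'\in[\sigma]}|g_b(x)-g_{b'}(x)|$$

*satisfy, for all $\sigma$ and all $x\in X$,*

$$\theta_\sigma\le\tfrac1{100},\qquad\lim_{n\to\infty}\theta_{\sigma n}=0,\qquad\lim_{n\to\infty}\operatorname{osc}(x,\sigma n)=0.\tag{1}$$

*Proof.* Apply Stegall's theorem to a separable subspace $X_0\subset X$ with nonseparable dual. The partitions $(\Delta_s)_{|s|=n}$ define a continuous map

$$\pi:\{f\in B_{X^*}:f|_{X_0}\in\Delta_\emptyset\}\to2^{\mathbb N}.$$

It is onto, by compactness and Hahn–Banach. Choose a minimal compact set $K$ with $\pi(K)=2^{\mathbb N}$, and put $K_s=K\cap\pi^{-1}[s]$. Every nonempty relatively open $O\subset K$ contains some $K_s$, because the closed set $\pi(K\setminus O)$ misses a cylinder.

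Let $\rho(x)=\max_{f\in K}f(x)$. Choose dense open sets $O_n\subset X$, $n\ge0$, such that $\rho$ is differentiable on $\bigcap O_n$. For finite binary sequences $t$ we construct points $u_t$, radii $r_t>0$ and binary sequences $s(t)$ such that, for $i=0,1$:

- $s(ti)$ extends $s(t)i$;
- $r_{ti}\le r_t/2$ and $\overline B(u_{ti},r_{ti})\subset B(u_t,r_t)\cap O_{|t|}$;
- $f(u_t)\ge\rho(u_t)-r_t/8$ for all $f\in K_{s(t)}$.

Start with $u_\emptyset=0$, $r_\emptyset=1$ and $s(\emptyset)=\emptyset$. Given $t$ and $i$, put $s=s(t)i$ and $u=u_t+\frac14r_tx_s\in B(u_t,r_t)$. Then

$$f(u)\ge\rho(u_t)+r_t/10\ \text{ on }K_s,\qquad f(u)\le\rho(u_t)+r_t/400\ \text{ on }K\setminus K_s.$$

Thus $\sup_{K\setminus K_s}f(u)<\rho(u)$. This inequality persists near $u$, so it holds at some $u_{ti}\in B(u_t,r_t)\cap O_{|t|}$. Choose $r_{ti}$ as required. The set

$$\{f\in K_s:f(u_{ti})>\rho(u_{ti})-r_{ti}/8\}$$

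is nonempty and open in $K$. It therefore contains some $K_{s(ti)}$, and $s(ti)$ extends $s$.

For $\xi\in2^{\mathbb N}$, the points $u_{\xi|n}$ converge to some $u\in\bigcap O_n$. Every $f\in\bigcap_nK_{s(\xi|n)}$ satisfies $f(u)=\rho(u)$. By (V), this intersection is a single point $g_\xi$. Compactness shows that $\xi\mapsto g_\xi$ is continuous.

Put $e_t=x_{s(t)}$. Since $g_\xi\in K_{s(t)}$ exactly when $\xi\in[t]$, the errors $\sup_\xi|g_\xi(e_t)-1_{[t]}(\xi)|$ are at most $1/100$ and tend to $0$ as $|t|\to\infty$.

Finally, reindex by encoding $(n_1,n_2,\dots)$ as $0^{n_1}10^{n_2}1\cdots$. The length of the code of $\sigma n$ tends to infinity with $n$. Together with uniform continuity of $\xi\mapsto g_\xi(x)$, this gives (1). ∎

### Encoding a parameter in the active index

**Proposition 6.** *Let $X$ be weak Asplund but not Asplund, and let $Z$ be a separable Banach space. Let $F:X\times Z\to\mathbb R$ be Lipschitz, and convex in its first variable. Then*

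$$E=\{(y,z):F(\cdot,z)\text{ is differentiable at }y\}$$

*is residual in $X\times Z$.*

*Proof.* The hypotheses are invariant under translations and dilations. By (B), it suffices to show that $E$ is residual in some nonempty open subset of $B(0,5)$. Multiplying $F$ by a positive constant, assume it is $\frac1{100}$-Lipschitz.

Take $g_b$ and $e_\sigma$ from Lemma 5. Choose a sequence $(d_n)$ in the open unit ball of $Z$, every tail of which is dense in that ball. For a finite or infinite sequence $b=(b_1,b_2,\dots)$ put

$$p_b=\sum_k2^{-k}e_{b|k},\qquad z_b=\sum_k2^{-k}d_{b_k}.$$

If $b$ extends $\sigma$, then

$$\|p_b-p_\sigma\|\le2\cdot2^{-|\sigma|},\qquad\|z_b-z_\sigma\|\le2^{-|\sigma|}.\tag{2}$$

Define functions on $X$ by

$$h_b(x)=g_b(x)+F(x-p_b,z_b),\qquad G(x)=\sup_{b\in\mathbb N^{\mathbb N}}h_b(x).$$

The $h_b$ are convex, equi-Lipschitz and uniformly bounded at $0$. Hence $G$ is convex and Lipschitz. Also, $b\mapsto h_b(x)$ is continuous for each $x$. Choose dense open sets $O_m\subset X$, $m\ge1$, such that $G$ is differentiable on $\bigcap O_m$.

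For generic $(y,z)$ in a suitable open set, we will find $b$ such that $z_b=z$, the point $y+p_b$ lies in $\bigcap O_m$, and $b$ is active at that point.

Consider the open sets

$$
\begin{aligned}
W_\sigma&=\Big\{x:\sup_{b\notin[\sigma]}h_b(x)<G(x)\Big\},\\
V_\sigma&=\Big\{x\in W_\sigma:\inf_{b\in[\sigma]}h_b(x)>G(x)-2^{-|\sigma|-2}\Big\},\\
R_\sigma&=(V_\sigma-p_\sigma)\times B(z_\sigma,2^{-|\sigma|-1}).
\end{aligned}
$$

If $W_\sigma\cap W_\tau\neq\emptyset$, then one of $\sigma,\tau$ extends the other.

**Step 1.** *If $t>0$ and $\inf_{b\in[\sigma]}h_b(x)\ge G(x)-t/2$, then $x+te_{\sigma n}\in V_{\sigma n}$ for all large $n$.*

Write $\tau=\sigma n$ and $x'=x+te_\tau$. For every $b$,

$$|h_b(x')-h_b(x)-t1_{[\tau]}(b)|\le t\theta_\tau+\tfrac{2t}{100}\le0.03\,t.$$

Thus $h_b(x')\ge G(x)+0.47\,t$ for $b\in[\tau]$, and $h_b(x')\le G(x)+0.03\,t$ otherwise. So $x'\in W_\tau$ and $G(x')=\sup_{b\in[\tau]}h_b(x')$.

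For $b,b'\in[\tau]$, (2) gives

$$|h_b(x')-h_{b'}(x')|\le\operatorname{osc}(x,\tau)+2t\theta_\tau+0.06\cdot2^{-|\tau|}.$$

The length $|\tau|$ does not depend on $n$. By (1), the right side is less than $2^{-|\tau|-2}$ for large $n$. Hence $x'\in V_\tau$.

**Step 2.** *For every $l$, the set $\bigcup_{|\tau|\ge l}V_\tau$ is dense in $X$.*

Given $x$ and $t>0$, choose $b$ with $h_b(x)>G(x)-t/2$. By continuity in $b$, Step 1 applies to $\sigma=b|k$ for all large $k$. It gives a point of the union within $2t$ of $x$.

**Step 3.** *$R_\sigma\subset\bigcup_nR_{\sigma n}$.*

Let $(y,z)\in R_\sigma$. Apply Step 1 with $x=y+p_\sigma$ and $t=2^{-|\sigma|-1}$. It gives $y+p_{\sigma n}\in V_{\sigma n}$ for all large $n$. Since $z_{\sigma n}=z_\sigma+td_n$, we also have $\|z-z_{\sigma n}\|<t/2$ for infinitely many $n$.

**Step 4.** Let $D_{\sigma,m}$ be the open set of pairs $(y,z)$ for which some proper extension $\tau$ of $\sigma$ satisfies

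$$(y,z)\in R_\tau,\qquad\operatorname{dist}(y+p_\tau,X\setminus O_m)>2\cdot2^{-|\tau|}.\tag{3}$$

*Then $R_\sigma\subset\overline{D_{\sigma,m}}$.*

Let $(y,z)\in R_\sigma$ and $k>|\sigma|$. By Step 3, $(y,z)\in R_\nu$ for some extension $\nu$ of $\sigma$ of length $k$. Put $x=y+p_\nu\in W_\nu$.

The open set $W_\nu\cap O_m\cap B(x,2^{-k})$ is nonempty, so it contains a ball $B(x_1,2r)$. By Step 2, there are $\tau$ and $x_2\in B(x_1,r)\cap V_\tau$ with $|\tau|\ge k$ and $2\cdot2^{-|\tau|}<r$.

Since $x_2\in W_\nu\cap W_\tau$, the sequence $\tau$ extends $\nu$. Therefore $(x_2-p_\tau,z_\tau)\in D_{\sigma,m}$. Its distance from $(y,z)$ is at most

$$\|x_2-x\|+\|p_\tau-p_\nu\|+\|z_\tau-z_\nu\|+\|z_\nu-z\|\le5\cdot2^{-k}.$$

As $k$ is arbitrarily large, the claim follows.

**Step 5.** By Step 4, each $R_\sigma\setminus D_{\sigma,m}$ is nowhere dense. There are countably many of these sets, so their union $Q$ is meager.

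By Step 2, some $V_{\sigma_0}$ meets the unit ball of $X$. By (2), $R_{\sigma_0}$ meets $B(0,5)$. It remains to show that $R_{\sigma_0}\setminus Q\subset E$.

Let $(y,z)\in R_{\sigma_0}\setminus Q$. Recursively choose a proper extension $\sigma_m$ of $\sigma_{m-1}$ such that (3) holds with $\tau=\sigma_m$. Put $b=\bigcup_m\sigma_m$ and $x=y+p_b$.

Since $(y,z)\in R_{\sigma_m}$ for all $m$, we have $z_b=z$. By (2) and (3), $x\in\bigcap O_m$. Passing to the limit in

$$h_b(y+p_{\sigma_m})>G(y+p_{\sigma_m})-2^{-|\sigma_m|-2}$$

shows that $b$ is active at $x$. By (V), $h_b$ is differentiable at $x$. Hence $F(\cdot,z)$ is differentiable at $y$. ∎

### Proof of Theorem 1

If $X$ is Asplund, then $X\times Z\in\widetilde{\mathcal S}$. Suppose it is not. A continuous convex function agrees locally with a globally Lipschitz convex function. By (B), it suffices to treat a Lipschitz convex $F$ on $X\times Z$.

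For a fixed direction $d$, the two-sided directional derivative of $F$ exists at $v$ exactly when

$$\inf_{t>0}\frac{F(v+td)+F(v-td)-2F(v)}t=0.$$

This defines a $G_\delta$ set. It is dense, because it omits only countably many points of each line parallel to $d$.

Intersect these sets over a countable dense set of directions in $\{0\}\times Z$, and intersect with the set $E$ of Proposition 6. At each point of the resulting residual set, any two subgradients of $F$ agree on both $X$ and $Z$. So $F$ is differentiable there.

For the last assertion, let $X\subset\widehat X$ be a closed weak Asplund subspace with separable quotient. Lift a dense sequence of the open unit ball of $\widehat X/X$ to the unit ball of $\widehat X$. The closed span $Z$ of the lifts maps onto $\widehat X/X$. Thus $\widehat X$ is a quotient of $X\times Z$, and is weak Asplund by Asplund's theorem on quotients. ∎

## 4. Hilbert factors: proof of Theorem 2

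Let $\varphi:Y\to B_{X^*}$ be a minimal usco. Let $\mathcal U$ be a base of nonempty open subsets of $Y$ with $|\mathcal U|\le\kappa$.

A *node* is a finite sequence $\sigma=(U_1\supseteq\dots\supseteq U_k)$ from $\mathcal U$. Write $U_\sigma=U_k$ and $U_\emptyset=Y$. A *branch* is an infinite sequence of the same kind. Choose an orthonormal family $(e_\sigma)$ in $H=\ell_2(\kappa)$ indexed by the nodes.

For a branch $b$, the set $K_b=\bigcap_k\overline{\varphi(U_{b|k})}$ is nonempty by compactness. Put

$$T=\{(f,b):f\in K_b\},\qquad T_\sigma=\{(f,b)\in T:b\in[\sigma]\}.$$

On $X\times H$ define

$$h_{f,b}(x,w)=f(x)+\sum_{k\ge1}2^{-k}\langle e_{b|k},w\rangle,\qquad G=\sup_{t\in T}h_t.$$

The function $G$ is convex and Lipschitz. Call a triple $(\sigma,v,r)$, with $v\in X\times H$ and $r>0$, *good* if

$$h_t(v)\ge G(v)-2^{-|\sigma|-3}r\quad\text{for all }t\in T_\sigma.$$

The triple $(\emptyset,0,1)$ is good.

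**Claim.** *Let $(\sigma,v,r)$ be good, let $U\subset U_\sigma$ be nonempty and open, and let $O\subset X\times H$ be dense and open. There is a good triple $(\tau,v',r')$ such that $\tau$ properly extends $\sigma$ and*

$$U_\tau\subset U,\qquad r'\le r/2,\qquad\overline B(v',r')\subset B(v,r)\cap O.$$

To prove this, form $\nu$ by appending to $\sigma$ a member of $\mathcal U$ contained in $U$. Adding $(0,\frac r2e_\nu)$ to $v$ raises $h_t$ by $2^{-|\sigma|-2}r$ for $t\in T_\nu$, and leaves the other $h_t$ unchanged. Hence the open set

$$W=\Big\{\sup_{t\notin T_\nu}h_t<G\Big\}$$

meets $B(v,r)$.

By density, choose $v'=(x,w)\in W\cap B(v,r)\cap O$ with $w$ orthogonal to all but finitely many members of the orthonormal family. Choose $j\ge|\nu|$ such that $w\perp e_\mu$ whenever $|\mu|>j$. Choose $r'$ as required, and put $\eta=2^{-j-5}r'$.

Since $v'\in W$, there is $(f,b)\in T_\nu$ with $h_{f,b}(v')>G(v')-\eta$. Since $f\in\overline{\varphi(U_{b|j})}$, property (M) gives $U'\in\mathcal U$ with $U'\subset U_{b|j}$ and

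$$f'(x)>f(x)-\eta\quad\text{for all }f'\in\varphi(U').$$

Form $\tau$ by appending $U'$ to $b|j$. If $(f',b')\in T_\tau$, then $b'|j=b|j$ and $f'(x)\ge f(x)-\eta$. Therefore

$$h_{f',b'}(v')\ge G(v')-2\eta=G(v')-2^{-|\tau|-3}r'.$$

This proves the claim.

Now choose dense open sets $O_n$ such that $G$ is differentiable on $\bigcap O_n$. Build a tree of good triples with root $(\emptyset,0,1)$. For each triple at level $n$, take a maximal family of successors as in the claim, with $O=O_n$, whose sets $U_\tau$ are pairwise disjoint. By the claim, their union is dense in $U_\sigma$.

Thus the sets $U_\sigma$ at level $n$ are disjoint and have a dense open union $Y_n$. A point $y\in\bigcap Y_n$ determines a chain $(\sigma_n,v_n,r_n)$, a branch $b=\bigcup\sigma_n$, and a limit $v=\lim v_n\in\bigcap O_n$.

Every $f\in\varphi(y)$ lies in $K_b$. Goodness gives $h_{f,b}(v)=G(v)$ in the limit. By (V), all these linear functionals $h_{f,b}$ equal the derivative of $G$ at $v$. Hence $\varphi(y)$ is a singleton.

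This proves the first assertion, and with it the implication "$\Leftarrow$". The converse holds because Hilbert spaces belong to $\widetilde{\mathcal S}$, which is closed under finite products. ∎

## 5. Failure of the product property: proof of Theorem 3

Let $C=2^{\mathbb N\times\mathbb N}$. For a sequence $g$ of ordinals, let $o(g)\in C$ be the characteristic function of the relation $\{(i,j):g(i)<g(j)\}$. Give $\omega_2$ the discrete topology. Then $o:\omega_2^{\mathbb N}\to C$ is continuous and has nowhere dense fibers.

We use basic facts about $L$ and forcing [Je]. Write $\mathrm{ZF}^-$ for ZF with collection and without the power set axiom.

**Lemma 7.** *Assume $V=L$. There is a set $A\subset C$ such that:*

*(a) every continuous map from a nonempty Baire space of weight at most $\aleph_1$ into $A$ is constant on some nonempty open set;*

*(b) $o^{-1}(A)$ is nonmeager in $\omega_2^{\mathbb N}$.*

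*Proof.* Let $\Gamma$ be the set of countable ordinals $\gamma$ such that $L_\gamma$ satisfies $\mathrm{ZF}^-$ and "$\omega_2$ exists", and every element of $L_\gamma$ is definable in $L_\gamma$ without parameters.

For $\gamma\in\Gamma$, let $g_\gamma:\mathbb N\to\omega_2^{L_\gamma}$ be the $<_L$-least function generic over $L_\gamma$ for the poset of finite sequences from $\omega_2^{L_\gamma}$. It exists because $L_\gamma$ is countable, and it is onto. Put

$$a_\gamma=o(g_\gamma),\qquad A=\{a_\gamma:\gamma\in\Gamma\}.$$

The map $\gamma\mapsto a_\gamma$ is definable without parameters in $L_{\omega_3}=H(\omega_3)$.

**Proof of (b).** We argue as in Jensen's proof of $\diamondsuit$. If (b) fails, there is a sequence $(D_n)$ of dense subsets of $\omega_2^{<\mathbb N}$ such that $o(g)\notin A$ whenever $g$ has an initial segment in every $D_n$. Take the $<_L$-least such sequence.

This sequence belongs to the countable elementary submodel $M\prec L_{\omega_3}$ consisting of the elements definable without parameters. By condensation, there is an isomorphism $j:L_\gamma\to M$, and $\gamma\in\Gamma$. By genericity, $g=j\circ g_\gamma$ has an initial segment in every $D_n$. But $o(g)=a_\gamma\in A$, a contradiction.

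**Proof of (a).** Suppose $\zeta:Y\to A$ is a counterexample. Index a base of nonempty open subsets of $Y$ as $(U_p)_{p\in P}$ with $P\subset\omega_1$, and order $P$ by inclusion of these sets. Let $Q$ be the set of triples $(p,c,i)$ such that coordinate $c$ of $\zeta$ is constantly $i$ on $U_p$.

In the Banach–Mazur game on a nonempty Baire space, the first player has no strategy that guarantees an empty intersection [Ke, Theorem 8.11]. Let the first player play sets $U_{p_n}$, while choosing increasing countable models $M_n\prec L_{\omega_3}$ that contain the poset $P$, the set $Q$, and $p_n$. By bookkeeping, this player can ensure that every dense subset of $P$ belonging to $M=\bigcup M_n$ contains some $p_n$. In some play of this strategy there is a point $y\in\bigcap U_{p_n}$. Put $a=\zeta(y)$.

Let $L_\beta$ be the transitive collapse of $M$. The $p_n$ generate a filter $\mathcal F$ that is generic over $L_\beta$ for a poset of size at most $\aleph_1$ in $L_\beta$. By continuity of $\zeta$, the conditions deciding any given coordinate are dense. Hence $a\in L_\beta[\mathcal F]$.

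Since $\zeta$ is nowhere locally constant, for each $a'\in C\cap M$ the conditions that disagree with $a'$ at some coordinate form a dense set in $M$. Hence $a\notin M$.

Write $a=a_\gamma$ with $\gamma\in\Gamma$. There are two cases.

- Suppose $\gamma<\beta$. Then $L_\beta$ contains $L_\gamma$ and its satisfaction relation. As every element of $L_\gamma$ is definable, $L_\gamma$ is countable in $L_\beta$. So $\gamma<\omega_1^{L_\beta}=M\cap\omega_1$. This gives $a_\gamma\in M$, a contradiction.
- Suppose $\gamma\ge\beta$. Then $\omega_2^{L_\gamma}\ge\omega_2^{L_\beta}$. The rank function of the well-founded relation $a$ is $g_\gamma$, so $g_\gamma$ belongs to the transitive $\mathrm{ZF}^-$ model $L_\beta[\mathcal F]$. Thus $\omega_2^{L_\beta}$ is countable there. This is impossible, since forcing of size at most $\aleph_1$ preserves $\omega_2$. ∎

Identify $C$ with a Cantor subset of $(0,1)$. Let

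$$K=([0,1]\times\{0\})\cup(A\times\{1\})$$

carry the lexicographic order topology. This is a compact split interval of the type used in [KMS, Ka]. Let $\pi:K\to[0,1]$ be the projection, and put $X=C(K)$.

For $a\in A$, let $u_a\in X$ be the indicator of $\{k:k\le(a,0)\}$. The functions $u_a$, together with $C[0,1]\circ\pi$, span a dense subspace of $X$. Indeed, after subtracting its finitely many jumps larger than $\varepsilon$, a function in $X$ is within $\varepsilon$ of $C[0,1]\circ\pi$. In particular, $X$ has density at most $\aleph_1$.

### The space $X$ is weak Asplund

The deduction from (a) follows [KMS, Ka]. We include it for completeness.

Let $\varphi:Y\to B_{X^*}$ be a minimal usco on a metrizable Baire space of weight at most $\aleph_1$. We show that it is single-valued on a residual set.

We may assume its values consist of positive measures. To see this, take a minimal usco contained in

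$$y\mapsto\{(\mu,\nu)\in B_{X^*}^2:\mu,\nu\ge0,\ \mu-\nu\in\varphi(y)\}.$$

By minimality of $\varphi$, its image under subtraction is $\varphi$. So it suffices to treat its two coordinate projections.

Each fixed $x\in X$ is constant on $\varphi(y)$ for a residual set of $y$. Since $C[0,1]$ is separable, there is a residual set $Y_0$ on which all members of $\varphi(y)$ have the same image $\mu_y$ under $\pi$. The map $y\mapsto\mu_y$ is weak* continuous on $Y_0$. For $y\in Y_0$ and $\nu\in\varphi(y)$,

$$\mu_y[0,a)\le\nu(u_a)\le\mu_y[0,a].$$

So if $y\in Y_0$ and $\varphi(y)$ is not a singleton, then $\mu_y$ has an atom $a\in A$ such that $u_a$ is nonconstant on $\varphi(y)$.

For a closed rational interval $I$ and a rational $q>0$, let $Y_{I,q}$ be the set of $y\in Y_0$ such that $\mu_y(I)<2q$ and $I$ contains such an atom of mass at least $q$. These countably many sets cover the points of $Y_0$ where $\varphi$ is not single-valued.

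For $y\in Y_{I,q}$, there is only one atom of mass at least $q$ in $I$; call it $\zeta(y)$. The map $\zeta:Y_{I,q}\to A$ is continuous. Indeed, if $y_n\to y$ in $Y_{I,q}$ and $\zeta(y_n)\to t$, then $\mu_y\{t\}\ge q$, so $t=\zeta(y)$.

Suppose $Y_{I,q}$ is nonmeager. By (B), it is everywhere nonmeager in some nonempty open set $U$. Then $U\cap Y_{I,q}$ is a Baire space. By (a), $\zeta$ takes a constant value $a$ on a set that is nonmeager in $Y$. This contradicts the generic constancy of $u_a$ on $\varphi(y)$. So $\varphi$ is generically single-valued.

Finally, the subdifferential of a continuous convex function on an open convex subset of $X$ contains a minimal usco. Wherever that usco is single-valued, the subdifferential has a selection that is weak* continuous at the point. The function is differentiable at such points [Ph, Proposition 2.8]. Hence $X$ is weak Asplund.

### The space $X\times\ell_2(\omega_2)$ is not weak Asplund

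Let $\psi:\omega_2^{\mathbb N}\to K$ be a minimal usco contained in $g\mapsto\pi^{-1}(o(g))$. Suppose $o(g)=a\in A$ and $\psi(g)$ is a singleton. The sets $\{k\le(a,0)\}$ and $\{k\ge(a,1)\}$ are open. By upper semicontinuity, $o$ has a local maximum or a local minimum at $g$.

The local extrema of $o$ form a meager set. Indeed, fix $n$ and consider the points $g$ at which $o$ attains its maximum or minimum over $[g|n]$. Within each cylinder of length $n$, they lie in at most two fibers of $o$. So they form a nowhere dense set.

By (b), $\psi$ is therefore two-valued on a nonmeager set. The space $K$ embeds in $(X^*,w^*)$, and $\omega_2^{\mathbb N}$ is completely metrizable of weight $\aleph_2$. Thus $X\notin\widetilde{\mathcal S}$, and Theorem 2 shows that $X\times\ell_2(\omega_2)$ is not weak Asplund. ∎

## 6. Stechkin's problem: proof of Theorem 4

Put $I=[0,\frac12]$ and $k(s,t)=e^{-(s-t)^2}$.

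**The norm.** The vectors

$$v_t=e^{-t^2}\big(\sqrt{2^n/n!}\;t^n\big)_{n\ge0}\in\ell_2$$

satisfy $\langle v_s,v_t\rangle=k(s,t)$. Hence

$$N(x)=\Big\|\sum_t|x_t|v_t\Big\|_2,\qquad e^{-1/8}\|x\|_1\le N(x)\le\|x\|_1.$$

Since $k>0$, $N$ is strictly increasing in each $|x_t|$. Thus

$$N(x+y)\le N(|x|+|y|)\le N(x)+N(y),$$

and $N$ is an equivalent norm.

Suppose $N(x)=N(y)=1$ and $N(x+y)=2$. Equality in the first inequality gives $|x+y|=|x|+|y|$. Equality in the second gives $\sum_t(|x_t|-|y_t|)v_t=0$. So all moments of the measure $\sum_te^{-t^2}(|x_t|-|y_t|)\delta_t$ vanish. It follows that $|x|=|y|$, and then $x=y$. Thus $N$ is strictly convex.

**Farthest points.** Let $r(x)=\sup_{t,\pm}N(x\pm e_t)$ and $U_x(t)=\sum_s|x_s|k(s,t)$. For each $t$,

$$\max_\pm N(x\pm e_t)^2=N(|x|+e_t)^2=N(x)^2+1+2U_x(t).$$

Both signs attain this maximum when $x_t=0$.

On $I^2$ we have $\partial_t^2k=(4(s-t)^2-2)k<0$. So, for $x\ne0$, the function $U_x$ has a unique maximizer $t(x)$. It depends continuously on $x$, because $\|U_x-U_y\|_\infty\le\|x-y\|_1$.

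Since $U_x'(0)\ge0\ge U_x'(\frac12)$, we always have $U_x'(t(x))=0$. Increasing $|x_s|$ for one $s\neq t(x)$ changes the derivative at that point, and so changes the maximizer. Hence $t(\cdot)$ is constant on no ball.

We claim that $E_n=\{x\neq0:|x_{t(x)}|>1/n\}$ is nowhere dense. Otherwise it is dense in an open $\ell_1$-ball $B$ avoiding $0$, with center $x^0$ and radius less than $1/(2n)$. On $E_n\cap B$, the map $t(\cdot)$ takes values in the finite set $\{s:|x_s^0|>1/(2n)\}$. By continuity and connectedness it is constant on $B$, a contradiction.

Therefore $x_{t(x)}=0$ for a residual set of $x$. Each such $x$ has exactly two farthest points, $e_{t(x)}$ and $-e_{t(x)}$. This proves part 1.

**Nearest points.** The set $\Omega=\{r<2\}$ is nonempty, open and bounded. Since $r$ is $1$-Lipschitz for $N$, each $x\in\Omega$ has distance at least $2-r(x)$ from the complement of $\Omega$.

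If $a\in\{\pm e_t\}$ is farthest from $x$, put

$$y=x+\frac{2-r(x)}{r(x)}(x-a).$$

Then $N(y-a)=2$ and $N(y-x)=2-r(x)$. So $y\in\partial\Omega$ is a nearest point to $x$ in the complement of $\Omega$. Different choices of $a$ give different points $y$.

Take a maximal disjoint family of sets $\Omega_i=x_i+\lambda_i\Omega$ with $\lambda_i>0$. Its union is dense and open. The complement $S$ of this union is closed, misses each $\Omega_i$, and contains each $\partial\Omega_i$. Hence a residual set of points of each $\Omega_i$ have at least two nearest points in $S$. Part 2 follows from (B). ∎
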